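\documentclass[11pt]{amsart}
\usepackage{amssymb,array,longtable,enumitem}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Oo}{\mathcal O}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vt}{\vartheta}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{consthm}[thm]{Construction-Theorem}
\newtheorem{fil}[thm]{Filter}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}

\begin{document}

\title{The stable surfaces of volume at most $1/6351$}
\author{Claude}
\date{Autonomous unpublished manuscript}

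\begin{abstract}
J.~Liu and W.~Liu proved that the minimal volume of a stable surface of Picard number one is $1/6351$. We drop the hypothesis on the Picard number and classify all stable surfaces of volume at most $1/6351$. There are exactly $48$, and each is determined by its volume. In Picard number one we also determine the next three volumes, $1/5871$, $1/5537$ and $1/5117$, and the surfaces attaining them. The main step is to show that the cyclic cover defined by the first pluricanonical section is birational to a K3 surface. No computer enumeration is used.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

All varieties are defined over $\CC$. A \emph{stable surface} is a connected projective semi-log canonical surface $X$ whose canonical divisor is ample. Its \emph{volume} is $K_X^2$, and its \emph{rank} is the Picard number $\rho(X)$.

\subsection{Background and the small-volume problem}

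The volumes of stable surfaces form a well-ordered set, by a theorem of Alexeev \cite{Ale94}. One can therefore ask for its first elements and for the surfaces realizing them. The following was known.

\smallskip

\noindent\textit{(a) Examples.} Alexeev and W.~Liu \cite{AL19a} constructed a klt surface of rank two and volume $1/48983$, the conjectured minimum; Totaro \cite{Tot24} realized it as a weighted hypersurface. The paper \cite{AL19a} also contains a surface of rank one and volume $1/6351$, and an example of Urz\'ua and Y\'a\~nez of volume $159/1216523$. Surfaces of rank one that come from four lines in the plane were studied in \cite{AL19b}, where the volume $1/5537$ appears.

\smallskip

\noindent\textit{(b) Lower bounds in arbitrary rank.} Alexeev and Mori \cite{AM04} gave an effective but extremely small bound. In the presence of a non-klt locus, sharp bounds are due to Koll\'ar \cite{Kol94}, J.~Liu--Shokurov \cite{LS23} and J.~Liu--W.~Liu \cite{LL23}. The last paper shows that $1/825$ is the smallest accumulation point of the volumes of normal stable surfaces.

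\smallskip

\noindent\textit{(c) Rank one.} The work closest to ours is \cite{LL26}. There J.~Liu and W.~Liu prove that $K_X^2\geq 1/6351$ in rank one, with equality for a single surface. Their proof filters more than $10^5$ baskets of singularities by computer.

\smallskip

Our main result covers the range of \cite{LL26} with no assumption on the rank.

\begin{thm}\label{thm:main}
Up to isomorphism there are exactly $48$ stable surfaces $X$ with
\[
K_X^2\leq\frac1{6351}.
\]
They are klt and have pairwise distinct volumes. They are listed in Table~\ref{table:48}.
\end{thm}

The list of volumes begins and ends as follows:
\[
\frac1{48983}<\frac1{31863}<\frac1{31075}<\frac2{57035}<\frac2{56459}<\frac1{19943}<\dots<\frac{11}{71079}<\frac1{6351}.
\]
The first surface is the one of Alexeev and W.~Liu, and the last is the only one of rank one. In rank one we go further.

\begin{thm}\label{thm:rank-one}
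Up to isomorphism there are exactly four stable surfaces of rank one with $K_X^2\leq 1/5100$. Their volumes are
\[
\frac1{6351},\qquad\frac1{5871},\qquad\frac1{5537},\qquad\frac1{5117}.
\]
\end{thm}

We do not use the results of \cite{LL26}, so we also obtain a computer-free proof of its main theorem.

\subsection{A K3 cover}

Both theorems come from the following structural statement.

\begin{thm}\label{thm:structure}
Let $X$ be a stable surface with $K_X^2\leq 1/5100$, and let $m\geq1$ be minimal with $|mK_X|\neq\emptyset$. Then $|mK_X|$ consists of a single divisor $D$, and:
\begin{enumerate}
\item the cyclic cover of degree $m$ defined by $D$ is birational to a K3 surface;
\item the log canonical model $(V,E)$ of $X\setminus D$ is plt, with $E\cong\PP^1$;
\item $X$ is obtained from $V$ by toric blow-ups at singular points on $E$, followed by the contraction of $E$.
\end{enumerate}
\end{thm}

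Cyclic covers by K3 surfaces are classical in the study of log Enriques surfaces \cite{Zha91,Bla95}. K3 surfaces enter problems on minimal volumes in \cite{LL23}, through an automorphism of order $11$, and in \cite{ALS25}. Cyclic covers of minimal degree with $p_g=1$ are also used in \cite{Com26}, to bound complements. Item (3) is analogous to the extraction and contraction of \cite[\S4]{LL26}, and \eqref{equ:volume} below is the counterpart of the volume formula given there.

\subsection{Outline of the strategy}

In \S\ref{sec:K3} we use the minimality of $m$ to control the logarithmic $2$-forms on the cyclic cover. Noether's formula then bounds $m$, and the smallness of $K_X^2$ forces the cover to be birational to a K3 surface. In \S\ref{sec:boundary} we show that the boundary of the cover is star-shaped. In \S\ref{sec:special} we recover $X$ from $(V,E)$ and compute its volume. In \S\ref{sec:reduction} five elementary filters reduce the possible pairs $(V,E)$ to a short list. The remaining arithmetic is done in \S\ref{sec:proof}.

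\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

For the minimal model program we follow \cite{KM98}, except that $a(F,X,B)$ denotes the log discrepancy. We write $P_n=h^0(X,nK_X)$, and $e(\cdot)$ for the topological Euler characteristic. A curve is \emph{fixed} by an automorphism if it is fixed pointwise.

Let a finite cyclic group $G$ act on an algebraic set $Y$, and let $\chi$ be a character of $G$. We write $b_{i,\chi}(Y)=\dim H^i_c(Y,\CC)_\chi$ and $e_\chi(Y)=\sum(-1)^ib_{i,\chi}(Y)$. Stratifying by stabilizers gives
\begin{equation}\label{equ:echi}
e_\chi(Y)=e\bigl(\{y\in Y\mid \chi|_{G_y}=1\}/G\bigr).
\end{equation}

\subsection{Frequently used criteria}

\begin{thm}[{\cite[Theorem 1.1 and Corollary 3.6]{LL23}}]\label{thm:klt}
A stable surface with $K_X^2<1/825$ is normal and klt.
\end{thm}

\begin{lem}[Adjunction, cf.\ {\cite[Theorem 3.36]{Kol13}}]\label{lem:adj}
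Let $(V,E)$ be a projective lc surface pair with $E$ reduced, and let $C\subset E$ be a component of geometric genus $g$. Then
\[
\lambda_C:=(K_V+E)\cdot C=2g-2+\sum_i\Bigl(1-\frac1{n_i}\Bigr),\qquad n_i\in\{2,3,\dots,\infty\}.
\]
The finite $n_i$ are the orders of the singular points of $V$ on $C$ at which $(V,E)$ is plt, and each branch of $C$ at a singular point of $E$ gives a term with $n_i=\infty$. In particular, if $\lambda_C>0$ then $\lambda_C\geq1/42$. If moreover $g>0$, or two of the $n_i$ are infinite, then $\lambda_C\geq1/2$.
\end{lem}

Let $\gamma$ be an automorphism of prime order $p$ of a K3 surface which multiplies the $2$-form by $\zeta_p\neq1$. A fixed point has \emph{type} $i\in\ZZ/p$ if the eigenvalues of $\gamma^*$ there are $\zeta_p^{-i}$ and $\zeta_p^{i+1}$. The types $i$ and $-1-i$ coincide, and the isolated fixed points are those of types $1,\dots,(p-1)/2$.

\begin{thm}[{\cite[Lemma 2.3 and Theorem 2.4]{AST11}}]\label{thm:AST}
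Suppose that $\gamma$ fixes exactly $\kappa$ curves, all rational. Then the numbers of isolated fixed points of types $1,2,\dots$ are
\[
\begin{array}{ll}
p=7:&2\kappa+2,\ 2\kappa+1,\ \kappa;\\
p=11:&2\kappa+1,\ 2\kappa,\ 2\kappa,\ 2\kappa+1,\ \kappa;\\
p=13:&2\kappa+1,\ 2\kappa+1,\ 2\kappa,\ 2\kappa-1,\ 2\kappa-2,\ \kappa-1;\\
p=17:&2\kappa,\ 2\kappa,\ 2\kappa,\ 2\kappa,\ 2\kappa+1,\ 2\kappa+2,\ 2\kappa+3,\ \kappa+1;\\
p=19:&2\kappa,\ 2\kappa,\ 2\kappa,\ 2\kappa+1,\ 2\kappa+2,\ 2\kappa+1,\ 2\kappa+1,\ 2\kappa,\ \kappa.
\end{array}
\]
The fixed locus has Euler characteristic $24-ph$, where $h$ is the multiplicity of the eigenvalue $\zeta_p$ on $H^2$.
\end{thm}

\begin{thm}[{\cite{Oka77}}]\label{thm:okada}
For $m>2$, the numbers $\cot(\pi i/m)$ with $0<i<m/2$ and $\gcd(i,m)=1$ are linearly independent over $\QQ$.
\end{thm}

\section{The K3 cover}\label{sec:K3}

\subsection{The complement of a pluricanonical divisor}

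Let $X$ be a klt stable surface and $D=\sum s_CC\in|nK_X|$. For a prime divisor $F$ over $X$ put
\[
\alpha(F):=a(F,X)+\tfrac1n\ord_FD>0 .
\]
The $n$-canonical form defining $D$ has order $n(\alpha(F)-1)$ along $F$, so $\alpha(F)\in\frac1n\ZZ$. A component $C$ of $D$ has $\alpha(C)=1+s_C/n$.

\begin{consthm}\label{ct:model}
The affine surface $U=X\setminus D$ has a projective klt compactification $V$, with reduced boundary $E=\sum E_i$, such that:
\begin{enumerate}
\item $(V,E)$ is lc, and $K_V+E\sim_\QQ\sum\alpha(E_i)E_i$ is ample;
\item $(K_V+E)^2=\sum\alpha(E_i)\lambda_{E_i}\leq(n+1)^2K_X^2$.
\end{enumerate}
Moreover, if $D$ has a non-rational component, or if $P_n\geq2$, then
\begin{equation}\label{equ:pencil}
K_X^2\geq\frac1{2n(n+1)}.
\end{equation}
\end{consthm}

\begin{proof}
Let $Y\to X$ be an isomorphism over $U$ and a log resolution near $D$. Let $B=\sum B_i$ be the reduced preimage of $D$; it is connected. The pair $(Y,B)$ is dlt, and $K_Y+B\sim_\QQ\sum\alpha(B_i)B_i$ is big. Let $N\leq\sum\alpha(B_i)B_i$ be the positive part of its Zariski decomposition.

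Suppose that some $B_i$ meets the support of $N$ without lying in it. Then $N\cdot B_i>0$, so $B_i$ is not in the negative part either, contradicting $\alpha(B_i)>0$. Hence $N$ has support $B$. Every complete curve meets $B$, so the morphism to the log canonical model $(V,E)$ contracts only components of $B$. This gives (1). The push-forward of $N$ to $X$ is at most $\sum(1+s_C/n)C\leq\frac{n+1}nD$, which gives (2).

For \eqref{equ:pencil}, by (2) it suffices to find a component $C$ of $D$ which survives on $V$ and has $\lambda_C\geq1/2$. A non-rational component has these properties, by Lemma~\ref{lem:adj} and because $V$ is klt.

If $P_n\geq2$, take $D$ general, $Y$ resolving the linear system, and $C$ a component of the moving part. We may assume that $C$ is rational. It is nef on $Y$, so it survives on $V$, and it has non-negative self-intersection on the minimal resolution of $V$. With the notation of Lemma~\ref{lem:adj}, it follows that $C^2\geq\sum1/n_i$ on $V$. Thus $\lambda_C\geq\alpha(C)C^2\geq\sum1/n_i$. Since $\lambda_C>0$, there are at least three $n_i$, so also $\lambda_C\geq1-\sum1/n_i$. Adding the two inequalities gives $\lambda_C\geq 1/2$.
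\end{proof}

\begin{nota}\label{nota:cover}
From now on $X$ is a stable surface with $K_X^2\leq1/5100$. It is klt by Theorem~\ref{thm:klt}. Let $m\geq 1$ be minimal with $P_m>0$, let $0\neq\xi\in H^0(mK_X)$ have divisor $D$, and let $U$, $(V,E)$, $\alpha(\cdot)$ be as above.

Let $\widetilde V\to V$ be the normal cover obtained by adjoining a $2$-form $\omega$ with $\omega^m=\xi$. It is irreducible: otherwise $\xi$ would be a proper power of a rational pluricanonical form, and that form would be regular. The Galois group $G$ is generated by $\sigma$ with $\sigma^*\omega=\zeta\omega$, $\zeta=e^{2\pi\sqrt{-1}/m}$. We identify a character of $G$ with its value at $\sigma$.

Let $\widetilde U$ and $\widetilde E$ be the reduced preimages of $U$ and $E$. The map $\widetilde U\to U$ is \'etale in codimension one and $\omega$ trivializes $K_{\widetilde U}$, so $\widetilde U$ has Du Val singularities. Let $\widehat U$ be its minimal resolution. Let $W$ be a smooth equivariant compactification of $\widehat U$ with normal crossing boundary $\Gamma$. The curve $\Gamma$ is connected and supports a big divisor. Note that
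\begin{equation}\label{equ:fixed}
\text{a curve fixed by some $\gamma\in G\setminus\{1\}$ lies in $\Gamma$, or is rational and disjoint from $\Gamma$.}
\end{equation}

For a prime divisor $F$ over $W$ put $A(F)=\ord_F\omega+1$. If $F$ lies over the divisor $F_0$ with ramification index $r$, then $A(F)=r\alpha(F_0)>0$. So $\omega$ is holomorphic on $W$. Hence $W$ has a unique minimal model $S$, and $G$ acts on it. As $\omega$ has no zero on $\widehat U$, we have $\widehat U=S\setminus\Gamma_S$, where $\Gamma_S$ is the image of $\Gamma$. The spaces $H^1(\Gamma)$, $H^1(\Gamma_S)$ and $H^1(\widetilde E)$ agree, because these curves differ by contractions of trees of rational curves.
\end{nota}

Put $\nu:=\vol(K_W+\Gamma)$. The divisor $K_{\widetilde V}+\widetilde E$ is the pull-back of $K_V+E$, so
\begin{equation}\label{equ:nu}
\nu=\sum_iA(\widetilde E_i)\lambda_{\widetilde E_i}=m(K_V+E)^2\leq m(m+1)^2K_X^2\leq\frac{m(m+1)^2}{5100}.
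\end{equation}
Rounded up, the last bound takes the following values.
\[
\setlength{\arraycolsep}{3.2pt}
\begin{array}{c|cccccccccccccc}
m&5&7&8&9&10&11&13&14&16&17&18&19&20&21\\\hline
\nu\leq&.036&.088&.128&.177&.238&.311&.4997&.618&.907&1.08&1.28&1.491&1.73&2
\end{array}
\]
By Lemma~\ref{lem:adj}, $\nu\geq1/42$, and $\nu\geq1/2$ if $H^1(\Gamma)\neq0$. Therefore
\begin{equation}\label{equ:m14}
m\geq5,\qquad\text{and}\qquad m\geq14\ \text{ if }H^1(\Gamma)\neq0 .
\end{equation}

\subsection{Forms and Euler characteristics}

\begin{lem}\label{lem:forms}
Only the characters $1$ and $\zeta$ occur in $H^0(K_W+\Gamma)$, and $\zeta$ has multiplicity at most $P_m$. Only $\zeta$ occurs in $H^0(K_W)$.
\end{lem}

\begin{proof}
Let $0\neq\eta\in H^0(K_W+\Gamma)$ have character $\zeta^{1-j}$ with $2\leq j\leq m$. Then $\eta\omega^{j-1}$ is a rational $j$-canonical form on $X$, regular in codimension one on $U$. Let $C$ be a component of $D$, and let $F$ lie over $C$ with ramification index $r$. Since $\ord_F\eta\geq-1$,
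\[
j+\ord_C(\eta\omega^{j-1})=\frac{\ord_F\eta+1}{r}+(j-1)\alpha(C)>j-1 .
\]
Thus $\eta\omega^{j-1}\in H^0(jK_X)$. This forces $j=m$ and proves the first assertion. A non-zero invariant holomorphic $2$-form would give $P_1>0$.
\end{proof}

\begin{lem}\label{lem:euler}
Assume that $b_{1,\zeta}(S)=0$. Let $\bar S$ be $S$, or the contraction of a $G$-stable Du Val configuration contained in $\Gamma_S$. Then $e_\chi(\bar S)\geq p_g(S)-b_{1,\chi}(S)$ for all $\chi\neq1$, and
\[
e(\bar S)\geq3+(m-1)p_g(S)-2q(S)-b_{1,1}(S).
\]
\end{lem}

\begin{proof}
Let $\Sigma\subset\bar S$ be the closed set of points with non-trivial stabilizer, and let $h=e((\bar S\setminus\Sigma)/G)$. By \eqref{equ:echi}, $e_\chi(\bar S)=h+e_\chi(\Sigma)$, and $e_\chi(\Sigma)=0$ when $\chi$ is faithful. By duality $b_{3,\zeta}=0$, so $h=b_{2,\zeta}(\bar S)\geq p_g(S)$ by Lemma~\ref{lem:forms}. This settles the faithful characters.

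Let $\chi\neq1$ be non-faithful. By Lemma~\ref{lem:forms} and the residue sequence, $H^0(\omega_\Gamma)\to H^1(K_W)$ is injective on the eigenspaces of $\chi$ and $\bar\chi$. Dually, $H^1(\Oo_W)\to H^1(\Oo_\Gamma)$ is surjective on them. As $\Gamma$ is nodal, $H^1(\Gamma,\mathbb R)$ injects into $H^1(\Oo_\Gamma)$, so $b_{1,\chi}(\Gamma)\leq b_{1,\chi}(S)$. Now $\Sigma$ lies in the disjoint union of the image of $\Gamma$, some trees of rational curves, and a finite set. Hence $H_1(\Sigma)$ injects into $H_1(\Gamma)$, and $e_\chi(\Sigma)\geq-b_{1,\chi}(S)$.

Finally $e_1(\bar S)\geq3-2b_{1,1}(S)$, because there is an invariant ample class. Sum over all characters.
\end{proof}

\begin{thm}\label{thm:K3}
We have $P_m=1$ and $m\leq22$. The surface $S$ is a K3 surface, and all components of $\Gamma$ are rational.
\end{thm}

\begin{proof}
Write $p_g=p_g(S)\geq1$ and $q=q(S)$. Noether's formula reads $e(S)=12(1+p_g-q)-K_S^2$, with $K_S^2\geq0$.

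\medskip

\noindent\textbf{Step 1.} We show that $P_m=p_g=1$ and $b_{1,1}(S)=0$.

If $b_{1,\zeta}(S)=0$, then Lemma~\ref{lem:euler} gives $12(1+p_g-q)\geq3+(m-1)p_g-4q$. So $(m-13)p_g\leq9$ and $m\leq22$. Suppose that $b_{1,\zeta}(S)\neq0$. All faithful characters have the same multiplicity in a rational representation, so $2q\geq\varphi(m)$ and
\begin{equation}\label{equ:phi}
\varphi(m)p_g\leq b_2(S)\leq10+12p_g-8q\leq10+12p_g-4\varphi(m).
\end{equation}
Then $\varphi(m)<12$, so $m\leq30$.

In both cases $2m(m+1)<5100$. By \eqref{equ:pencil}, $P_m=1$ and all components of $D$ are rational. Hence $p_g=1$ by Lemma~\ref{lem:forms}. The Albanese morphism of $X$ contracts the ample divisor $D$, so $b_{1,1}(S)=2q(X)=0$.

\medskip

\noindent\textbf{Step 2.} We show that $q=0$ and that the components of $\Gamma$ are rational.

Suppose that $q>0$. If $b_{1,\zeta}(S)=0$, then $24-12q\geq m+2-2q$. Otherwise \eqref{equ:phi} gives $\varphi(m)\leq4$. In both cases $m\leq12$. But the Albanese map of $W$ cannot contract the support of a big divisor, so $H^1(\Gamma)\neq0$. This contradicts \eqref{equ:m14}. Thus $q=0$, and $m\leq22$ by Step 1.

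Now $G$ acts trivially on $H^0(\omega_\Gamma)=H^0(K_W+\Gamma)/\CC\omega$. A non-rational component of $\Gamma$ would therefore lie over a non-rational divisor over $X$. As $X$ is klt, this divisor would be a component of $D$, which Step 1 excludes.

\medskip

\noindent\textbf{Step 3.} We exclude Kodaira dimension one.

In this case $S$ is elliptic over $\PP^1$ with $\chi(\Oo_S)=2$, and $\operatorname{div}\omega=\sum(m_i-1)F_i\neq0$, where the $m_iF_i$ are the multiple fibres. So $F_1\subset\Gamma_S$, and by Step 2 it has type $I_n$ with $n\geq1$. Thus $m\geq14$ by \eqref{equ:m14}.

Let $f$ be a coordinate on the base with its pole under $F_1$. Then $f\omega\in H^0(K_W+\Gamma)$. By Lemma~\ref{lem:forms}, after adding a constant to $f$ we have $\sigma^*f=\zeta^{-1}f$. The $j$-invariant of the fibres is then a function of $f^m$ with a pole of order $n$ at infinity, so $n\geq m$. Some fibre over $\CC^*$ has positive Euler characteristic, since otherwise the period map on the universal cover of $\CC^*$ would be constant. Its orbit consists of $m$ fibres. Hence $24\geq n+m\geq28$, a contradiction.

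\medskip

\noindent\textbf{Step 4.} We exclude surfaces of general type.

Let $R=\operatorname{div}\omega$ on $S$, and let $\mu$ be the largest multiplicity of $R$ at a point. The pair $(S,R/\mu)$ is lc and $R$ is supported on $\Gamma_S$, so
\[
\nu\geq(1+1/\mu)^2K_S^2 .
\]
Lemma~\ref{lem:euler} gives $m\leq22-K_S^2$. Comparing with \eqref{equ:nu}, we get $K_S^2=1$ and $17\leq m\leq21$.

Write $R=R_1+R_0$, where $R_1$ is a prime divisor with $K_S\cdot R_1=1$, and $R_0$ is supported on $r\geq0$ smooth rational $(-2)$-curves. Contracting these curves and applying Lemma~\ref{lem:euler} gives $23-r\geq m+2$, that is, $r\leq21-m$. By adjunction, $2p_a(R_1)=4+R_0^2$. So $R_1$ has at most double points, and $R_0^2\geq-4$.

By Cauchy--Schwarz, the square of a coefficient of $R_0$ is at most $4$ times the corresponding diagonal entry of the inverse Cartan matrix. These entries are at most $2/3$ if $r\leq2$, and at most $2$ if $r\leq4$. So the coefficients are at most $1$ and $2$ respectively. At most two $(-2)$-curves pass through a point. Hence $\mu\leq2,3,4,6,6$ for $m=21,20,19,18,17$, and accordingly
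\[
\nu\geq\tfrac94,\ \tfrac{16}9,\ \tfrac{25}{16},\ \tfrac{49}{36},\ \tfrac{49}{36}.
\]
Each of these contradicts \eqref{equ:nu}.

So $S$ has Kodaira dimension zero, $p_g=1$ and $q=0$. It is a K3 surface.
\end{proof}

\subsection{The order of the group}

\begin{prop}\label{prop:order}
Either $5\leq m\leq10$, or $m\in\{11,13,14,17,19\}$. In the second case let $p$ be the largest prime factor of $m$, and let $\gamma\in G$ have order $p$. Then the numbers of fixed curves and isolated fixed points of $\gamma$ on $S$ are at most the following.
\[
\begin{array}{c|c|l}
m&\text{curves}&\text{points of types }1,2,\dots\\\hline
11&1&3,2,2,3,1\\
13&1&3,3,2,1,0,0\\
14&1&4,3,1\\
17&0&0,0,0,0,1,2,3,1\\
19&0&0,0,0,1,2,1,1,0,0
\end{array}
\]
\end{prop}

\begin{proof}
All curves fixed by non-trivial elements of $G$ are rational, by \eqref{equ:fixed} and Theorem~\ref{thm:K3}. Let $\sigma$ have $\kappa$ fixed curves, and eigenvalues $\zeta^{-i},\zeta^{i+1}$ at its isolated fixed points. The holomorphic Lefschetz formula is
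\[
1+\zeta^{-1}=\sum\frac1{(1-\zeta^{-i})(1-\zeta^{i+1})}+\kappa\frac{1+\zeta}{(1-\zeta)^2}.
\]
Put $c_i=\cot(\pi i/m)$. Multiplying by $4\zeta^{1/2}\sin(\pi/m)$ gives
\[
4\sin(2\pi/m)=-\sum(c_{-i}+c_{i+1})-2\kappa c_1 .
\]
An eigenvalue $\zeta^a$ with $\gcd(a,m)>1$ belongs to the direction of a rational curve fixed by a non-trivial power of $\sigma$. This curve is $\sigma$-stable, and its other $\sigma$-fixed point has the eigenvalue $\zeta^{-a}$. These terms cancel in pairs. So $4\sin(2\pi/m)$ is an \emph{integral} combination of the numbers in Theorem~\ref{thm:okada}. On the other hand, it has the following expansions.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|l||c|l}
m&4\sin(2\pi/m)&m&4\sin(2\pi/m)\\\hline
12&\frac12(c_1+c_5)&20&\frac12(c_3+c_7)\\
15&\frac12(c_1-c_2+c_4-c_7)&21&\frac14(c_1+c_2-3c_4-c_5+c_8-c_{10})\\
16&\frac12(c_1-c_3-c_5+c_7)&22&\frac13(c_1-2c_3+c_5-c_7+c_9)\\
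18&\frac13(c_1-c_5-2c_7)&&
\end{array}
\]
By Theorem~\ref{thm:okada}, these seven values of $m$ do not occur.

By Lemma~\ref{lem:euler}, every non-trivial character of $G$ occurs in $H^2(S)$. So $h\geq m/p$ in Theorem~\ref{thm:AST}, and the fixed locus of $\gamma$ has Euler characteristic at most $24-m$. The stated bounds follow from that theorem.
\end{proof}

\section{The shape of the boundary}\label{sec:boundary}

From now on $W\to S$ is the minimal sequence of blow-ups after which the reduced total transform $\Gamma$ of $\Gamma_S$ has only ordinary nodes. A component $F\subset\Gamma$ has $A(F)=1$ exactly when it is not exceptional over $S$.

The \emph{valence} $\beta_F$ is the number of points of the normalization of $F$ lying over nodes of $\Gamma$. We call $F$ \emph{branching} if $\beta_F\geq3$. By minimality, every exceptional $(-1)$-curve is branching. A branching component exists: otherwise $W=S$, and $\Gamma$ is a negative semi-definite chain or cycle.

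A \emph{twig} at a branching component $F$ is a chain $T_1,\dots,T_l$ of non-branching components such that $T_1$ meets $F$ and $T_l$ has valence one. We have $e_i:=-T_i^2\geq2$. Put
\[
d_0=0,\qquad d_1=1,\qquad d_{i+1}=e_id_i-d_{i-1}.
\]
The twig contracts to a cyclic quotient singularity of order $n=d_{l+1}$, the \emph{order} of the twig. We call $\Gamma$ a \emph{star} if it consists of one smooth branching component and its twigs.

\subsection{Twigs}

Set $A=A(F)$, $T_0=F$, and formally $A(T_{l+1})=1$. Adjunction on $T_i$ gives $A(T_{i-1})+A(T_{i+1})=e_iA(T_i)$. Hence
\begin{equation}\label{equ:wronski}
d_{i+1}A(T_i)-d_iA(T_{i+1})=A\qquad(0\leq i\leq l).
\end{equation}
Since $\gcd(d_l,n)=1$, the case $i=l$ shows that $\gcd(n,A)=1$.

\begin{fil}[Coprimality filter]\label{fil:coprime}
Suppose that $\gamma\in G$ has prime order $p$ and fixes the branching component $F$. Then $p$ divides neither $A(F)$ nor the order of any twig at $F$.
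\end{fil}

\begin{proof}
Let $\gamma$ act by $\epsilon\neq1$ on the conormal bundle of $F$. Then $\gamma^*\omega=\epsilon^A\omega$, so $p\nmid A$. By induction along the twig, the eigenvalues of $\gamma^*$ at $T_i\cap T_{i+1}$ are
\begin{equation}\label{equ:eigen}
\epsilon^{-d_i}\quad\text{and}\quad\epsilon^{d_{i+1}}.
\end{equation}
For $i=l$ the same holds at a fixed point of $T_l$ which is not a node of $\Gamma$. If $p\mid n$, then a fixed curve crosses $T_l$ at this point, contradicting \eqref{equ:fixed}.
\end{proof}

As in the theory of open surfaces \cite{Fuj82}, we compute $\nu$ by contracting all twigs. On the resulting surface the log canonical divisor is $\sum A(F)F$. It has degree zero on the non-branching components, and on a branching component it has degree
\[
\lambda_F=\beta_F-2-\sum_{\text{twigs at }F}\frac1n .
\]
If $\Gamma$ is a star, then $\lambda_F>0$ by bigness. Otherwise every $\lambda_F$ is $0$, or $1/6$, or at least $1/4$. In both cases the log canonical divisor is nef, so
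\begin{equation}\label{equ:nu-graph}
\nu=\sum_{F\text{ branching}}A(F)\lambda_F .
\end{equation}

\begin{fil}[Involution filter]\label{fil:inv}
Let $m$ be even and let $\iota\in G$ be the involution.
\begin{enumerate}
\item Every fixed point of $\iota$ on $\Gamma_S$ lies on exactly one $\iota$-fixed component of $\Gamma_S$.
\item Suppose that $\Gamma$ is a star whose centre $F$ has $A(F)=1$ and is not fixed by $\iota$. Then exactly two twigs are $\iota$-stable, both have even order, there are at least four twigs, and $\nu\geq1/4$.
\end{enumerate}
\end{fil}

\begin{proof}
As $\iota^*\omega=-\omega$, the fixed locus of $\iota$ on $S$ is a disjoint union of smooth curves. So (1) follows from \eqref{equ:fixed}. In (2) we have $W=S$, and each of the two fixed points on $F$ lies on a twig whose first component is fixed. By (1), fixed and non-fixed components alternate along this twig, and the last one is fixed. So the twig consists of an odd number of $(-2)$-curves. The remaining twigs come in pairs, and there is at least one pair. Now use \eqref{equ:nu-graph} and $\nu>0$.
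\end{proof}

\subsection{The boundary is a star}

\begin{prop}\label{prop:star}
$\Gamma$ is a star. If $m\geq11$, its centre is fixed by the element $\gamma$ of Proposition~\ref{prop:order}.
\end{prop}

\begin{proof}
\textbf{Step 1.} We treat the case $m\leq10$.

Here $\nu<1/4$, and $\Gamma$ is a tree by \eqref{equ:m14}. Suppose that it is not a star. By \eqref{equ:nu-graph}, exactly one $F$ has $\lambda_F\neq0$, and $\lambda_F=1/6$. So $F$ has valence three and exactly two twigs, of orders $2$ and $3$. Then $G$ fixes three points of $F$, hence fixes $F$. Filter~\ref{fil:coprime} gives $m\in\{5,7\}$, and then $\nu<1/6$ by \eqref{equ:nu}. This is a contradiction.

\medskip

\noindent\textbf{Step 2.} For $m\geq11$ we show that $\gamma$ fixes every branching component.

Since $\nu<3/2$ and $\lambda_F\geq\beta_F/2-2$, all valences are at most $6<p$. A component with $\lambda_F>0$ is $\gamma$-stable, since otherwise $\nu\geq p/6$, contradicting \eqref{equ:nu}. By connectedness, $\gamma$ acts trivially on the dual graph. So it fixes every branching component.

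By Proposition~\ref{prop:order}, at most one branching component has $A=1$, and none does if $m\geq17$. If $m=19$, none has $A=2$ either. Indeed, such a curve is the blow-up of a point at which $\gamma$ acts as a scalar, and that point would have type $9$.

\medskip

\noindent\textbf{Step 3.} We exclude trees which are not stars.

Such a tree has two branching components $F$ with exactly $\beta_F-1$ twigs. Consider one with $A=A(F)\geq2$.

It cannot have two twigs of order $2$. Indeed, a $(-2)$-curve meeting the exceptional curve $F$ has $K_W$-degree zero, so it is exceptional too. Two such twigs would become intersecting $(-1)$-curves when $F$ is contracted, contradicting negative definiteness.

If $F$ has at least three twigs, then $\lambda_F\geq1/2$. If it has two, then $\lambda_F=1-1/n_1-1/n_2$ with $n_1,n_2$ prime to $A$. It follows that $A\lambda_F\geq2/3$ if $A=2$, and $A\lambda_F\geq3/4$ if $A\geq3$. By Step 2, $\nu\geq2/3$ for $m\leq14$, $\nu\geq4/3$ for $m=17$, and $\nu\geq3/2$ for $m=19$. All three contradict \eqref{equ:nu}.

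\medskip

\noindent\textbf{Step 4.} We exclude cycles.

If $\Gamma$ contains a cycle, then $m\geq14$, and the cycle contains a branching component $F$. Either $\lambda_F\geq2/3$, or $\lambda_F=1/2$ and $F$ has valence three with one twig of order $2$. In the second case $A(F)$ is odd. This again gives $\nu\geq4/3$ for $m=17$ and $\nu\geq3/2$ for $m=19$.

For $m=14$ we have $\nu<2/3$. So $A(F)=1$, $\lambda_F=1/2$, and no other component has $\lambda>0$. Then $\iota$ preserves $F$ and its twig. By Filter~\ref{fil:coprime} it does not fix $F$, so it exchanges the other two nodes on $F$. Its second fixed point on $F$ is then a smooth point of $\Gamma$, contradicting Filter~\ref{fil:inv}(1).
\end{proof}

Let $F$ be the centre of the star and $A=A(F)$. Write $\#\Gamma_S$ for the number of components of $\Gamma_S$. If $A=1$, then $W=S$, and a twig of order $n$ consists of $n-1$ curves.

\begin{lem}\label{lem:weighted}
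Suppose that $A\geq2$. Then $m\geq11$, and $F$ is the divisor of a weighted blow-up of a point of $S$ with weights
\[
(a,b)\in\{(1,1),(1,2),(1,3),(2,3),(2,5)\},\qquad A=a+b .
\]
There are exactly three twigs. Their orders are $a+l_1A$, $b+l_2A$, $1+l_3A$, with $l_i\geq0$ and $\sum l_i=\#\Gamma_S$.
\end{lem}

\begin{proof}
The curve $F$ is the only exceptional $(-1)$-curve, and it meets at most two other exceptional curves. So the exceptional locus is a chain with one $(-1)$-curve. This is the resolution of a weighted blow-up with coprime weights $a\leq b$. The two sides of the chain have determinants $a$ and $b$, and $A=a+b$. By \eqref{equ:wronski}, each non-exceptional component of a twig increases its order by $A$. Thus the orders are $a+l_1A$, $b+l_2A$ and numbers of the form $1+l_iA$, where the value $1$ means that the twig is absent.

Four or more twigs give $\nu\geq4/3$ if $A=2$, and $\nu\geq3/2$ if $A\geq3$. Both are impossible, since $A\neq2$ for $m=19$. With three twigs, the smallest possible orders are $(A-1,A+1,A+1)$ if $a=1$, and $(a,b,A+1)$ otherwise. For $(a,b)$ outside the stated list these already give $\nu>3/2$. For $(a,b)$ in the list, the smallest positive values of $\nu$ are respectively
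\[
\tfrac4{15},\quad\tfrac9{28},\quad\tfrac{16}{15},\quad\tfrac{25}{66},\quad\tfrac{49}{40}.
\]
So $m\geq11$ by \eqref{equ:nu}.
\end{proof}

\begin{fil}[Fixed-point filter]\label{fil:types}
Let $\gamma\in G$ have prime order $p$ and fix $F$. A twig of order $n$ carries fixed points of $\gamma$ on $S$ of the types $d/A\in\ZZ/p$, one for each positive term $d$ of the sequence $n-A,\,n-2A,\dots$. If $A\geq2$, the image of $F$ is a further fixed point, of type $-a/A$. All these points are distinct, so for $m\geq11$ they obey the bounds of Proposition~\ref{prop:order}.
\end{fil}

\begin{proof}
Apply \eqref{equ:eigen} to the non-exceptional $T_i$, using $\epsilon^A=\zeta_p$ and $d_{i+1}=d_i+A$. At the image of $F$ the eigenvalues are $\epsilon^a$ and $\epsilon^b$.
\end{proof}

\section{Special divisorial valuations}\label{sec:special}

By Proposition~\ref{prop:star}, $\widetilde V$ is obtained from $W$ by contracting the twigs and the exceptional curves of $\widehat U\to\widetilde U$. So $(V,E)$ is plt and $E\cong\PP^1$. Put $\alpha=\alpha(E)$ and $\lambda=\lambda_E$, and let $m_F$ be the order of the subgroup of $G$ fixing $F$. Then
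\[
K_V+E\sim_\QQ\alpha E,\qquad\alpha=A/m_F,\qquad\alpha\lambda=\nu/m .
\]
We have $\alpha\leq1$, because $A\geq2$ implies $A\leq7\leq m_F$.

The different on $\widetilde E$ is the orbifold pull-back of the different on $E$. So if $m_F=m$, the singular points of $V$ on $E$ have the same orders as the twigs. If $m_F=m/2$, the orders at the two branch points of $F\to E$ are doubled.

The next definition applies to any projective plt pair $(V,E)$ such that $E\cong\PP^1$ is ample and $K_V+E\sim_\QQ\alpha E$ with $0<\alpha\leq1$.

\begin{defn}\label{defn:special}
Write a singular point of $V$ on $E$ as $\frac1n(c,1)$, with $E$ given by the vanishing of the first coordinate. A \emph{special valuation} over this point is a toric divisor $C$ whose primitive vector $\frac1n(k,j)\in\ZZ^2+\ZZ\frac1n(c,1)$ satisfies
\[
0<j<n\qquad\text{and}\qquad\delta:=\frac{\alpha k+j}n-1>0 .
\]
We attach to it the numbers
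\[
x=\frac k{nj},\qquad y=\frac\delta j,\qquad\vt=\frac{\alpha x}y,\qquad\vt'=\vt-\frac\lambda y .
\]
Let $\Cc$ be a non-empty finite set of special valuations. Order its members over each point by increasing $x$. Let $(\Delta x,\Delta y)$ be the difference between $(x,y)$ for a member and for its predecessor, or $(x,y)$ itself for a first member. Put
\[
u=\frac{\sum_\Cc\Delta y}{\sum_\Cc\Delta x-E^2}.
\]
We call $\Cc$ \emph{admissible} if $u$ is defined, $0<u<\alpha$, and over each point the slopes $\Delta y/\Delta x$ are strictly increasing and less than $u$.
\end{defn}

\begin{consthm}\label{ct:blowup}
Let $\Cc$ be admissible, and let $Z\to V$ extract $\Cc$.
\begin{enumerate}
\item The strict transform of $E$ can be contracted. The result is a klt stable surface $X_\Cc$ with $\rho(X_\Cc)=\rho(V)+\#\Cc-1$ and
\begin{equation}\label{equ:volume}
K_{X_\Cc}^2=\sum_\Cc\Delta y\Bigl(u-\frac{\Delta y}{\Delta x}\Bigr).
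\end{equation}
\item Put $w=\alpha/u$ and $\vt_0=\max_\Cc\vt$. Then $\vt'\leq w<\vt$ for every member of $\Cc$, and $K_{X_\Cc}^2\geq\alpha\lambda/(w\vt_0)$. If $\#\Cc=1$, then $w=\vt'$ and $K_{X_\Cc}^2=\alpha\lambda/(\vt\vt')$.
\end{enumerate}
Conversely, in Notation~\ref{nota:cover} the components of $D$ form an admissible set $\Cc$, with $\delta=s_C/m$, and $X\cong X_\Cc$.
\end{consthm}

\begin{proof}
First let $\Cc$ be any finite set of special valuations, and let $E_Z$ be the strict transform of $E$. The pair $(Z,E_Z)$ is plt, and $1+\delta=a(C,V,(1-\alpha)E)$. So for every $t\in\QQ$,
\[
K_Z+(1-\alpha+t)E_Z\sim_\QQ L_t:=tE_Z+\sum_\Cc\delta C .
\]
Let $C_1,\dots,C_l$ be the members over one point, and put $C_i'=j_iC_i$ and $x_0=0$. The toric intersection numbers are
\[
C_i'\cdot C_{i+1}'=\frac1{x_{i+1}-x_i},\qquad C_l'\cdot E_Z=1,\qquad C_i'^2=-\frac1{x_i-x_{i-1}}-\frac1{x_{i+1}-x_i},
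\]
where the last term is omitted for $i=l$. Also $E_Z^2=E^2-\sum\Delta x$. Hence $L_t\cdot C_i'$ is the $(i+1)$-st slope minus the $i$-th slope, the $(l+1)$-st slope being $t$, and
\[
L_t\cdot E_Z=\sum\Delta y-t\Bigl(\sum\Delta x-E^2\Bigr).
\]

(1) If $\Cc$ is admissible, then $L_u$ has degree zero on $E_Z$ and positive degree on the members of $\Cc$. It has positive degree on every other curve, because its support is the preimage of the ample curve $E$. So the ample model of the klt pair $(Z,(1-\alpha+u)E_Z)$ contracts exactly $E_Z$. Summation by parts in $L_u^2=\sum y_i\,L_u\cdot C_i'$ gives \eqref{equ:volume}.

(2) The ratio $y/x$ is an average of slopes, so $y/x<u$, that is, $w<\vt$. In the identity $uE^2=\sum(u\Delta x-\Delta y)$ all terms are positive. So $uE^2\geq ux-y$ for every member. Since $\lambda=\alpha E^2$, this says $\vt'\leq w$. The least slope is $\alpha/\vt_0$, so \eqref{equ:volume} is at least $(\alpha/\vt_0)\,uE^2=\alpha\lambda/(w\vt_0)$. For $\#\Cc=1$ the last two inequalities are equalities.

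We turn to the converse. As $\alpha\leq1$, the divisor $E$ is not a component of $D$. So $E$ is exceptional over $X$, and each component $C$ of $D$ has a point of $E$ as its centre on $V$. Put $t=\frac1m\ord_ED=\alpha-a(E,X)\in(0,\alpha)$. On a common resolution, the pull-back of $D/m$ is nef and pushes forward to $tE$ on $V$. The negativity lemma gives $s_C/m\leq t\ord_CE<\alpha\ord_CE$. Since
\[
1+s_C/m=\alpha(C)=a(C,V,E)+\alpha\ord_CE,
\]
we get $a(C,V,E)<1$.

In a toric chart, a non-toric divisor has log discrepancy at least $1$ with respect to the full toric boundary. So $C$ is toric, with $j/n=a(C,V,E)<1$. It is therefore special, with $\delta=s_C/m$. The map $X\dashrightarrow Z$ contracts no curve, so its inverse is a morphism. This morphism contracts exactly $E_Z$, and $L_t$ is the pull-back of $D/m$. The intersection numbers above show that $t=u$ and that $\Cc$ is admissible.
\end{proof}

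We denote a special valuation by $(n,j,s)$, where $\delta=s/m$, and abbreviate $(n,1,1)$ to $(n)$. Then
\begin{equation}\label{equ:theta}
\vt=1+\frac{m(n-j)}{ns},\qquad\vt'=\vt-\frac{\lambda mj}s .
\end{equation}
Suppose that $m_F=m$. Since $\alpha(\cdot)$ takes values in $\frac1m\ZZ$ and $\gcd(A,n)=1$, the lattice in Definition~\ref{defn:special} is given by $n\mid Ak+mj$. So a triple with $0<j<n$ and $s\geq1$ is a special valuation if and only if
\begin{equation}\label{equ:primitive}
k=\frac{n(m+s)-mj}A\in\ZZ\qquad\text{and}\qquad\gcd(k,j,m+s)=1 .
\end{equation}
For $A=1$ this just says $\gcd(j,m+s)=1$.

\begin{fil}[Volume filter]\label{fil:volume}
If $n$ is the largest order of a singular point of $V$ on $E$, then
\[
K_X^2\geq\frac{\nu}{mw\vt_0}>\frac\nu{m\vt_0^2}\geq\frac\nu{m(m+1-m/n)^2}.
\]
\end{fil}

\begin{proof}
Combine Construction-Theorem~\ref{ct:blowup}(2) with \eqref{equ:theta}.
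\end{proof}

\begin{fil}[Rank filter]\label{fil:rank}
We have $\rho(V)=e(U)$. If $\rho(X)=1$, then $\#\Cc=1$, the group $G$ acts freely on $\widehat U$, and $\#\Gamma_S\equiv23\pmod m$.
\end{fil}

\begin{proof}
The klt surface $V$ has $p_g=q=0$, so $e(V)=2+\rho(V)$ and $e(U)=\rho(V)$. If $\rho(X)=1$, then $\#\Cc=\rho(V)=1$. By \eqref{equ:echi}, $e(U)$ equals $e_\zeta(\widetilde U)$ plus the number of non-free orbits in $\widetilde U$. Since $e_\zeta(\widetilde U)=e_\zeta(\widetilde V)\geq1$, there are no such orbits. So $m$ divides $e(\widehat U)=24-(\#\Gamma_S+1)$.
\end{proof}

\section{Reduction to finitely many pairs}\label{sec:reduction}

\subsection{Stars with exceptional centre}

\begin{prop}\label{prop:A2}
If $A\geq2$, then $K_X^2>1/6000$ and $\rho(X)\geq2$.
\end{prop}

\begin{proof}
We describe a star by the orders of its twigs. If $m\leq14$, then $\nu\leq.618$, and Lemma~\ref{lem:weighted} leaves
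\[
A=2:\ (3,3,n)_{n\geq5},\ (3,5,5);\qquad A=3:\ (2,4,n)_{n\geq7};\qquad A=5:\ (2,3,n)_{n\geq11}.
\]

\noindent\textbf{Case 1.} $m=11$. By \eqref{equ:nu} the star is $(3,3,5)$. Filter~\ref{fil:volume} gives $K_X^2>1/3962$, a contradiction.

\smallskip

\noindent\textbf{Case 2.} $m=13$. Filter~\ref{fil:types} excludes $A=2$, and \eqref{equ:nu} leaves $(2,4,7)$, $(2,4,10)$ and $(2,3,11)$. Filter~\ref{fil:volume} gives $K_X^2>1/6000$ for each. As $\#\Gamma_S\leq4$, Filter~\ref{fil:rank} gives $\rho(X)\geq2$.

\smallskip

\noindent\textbf{Case 3.} $m=14$. If $A=3$ or $5$, the three orders are distinct, so $G$ fixes $F$. This contradicts Filter~\ref{fil:coprime}. So $A=2$. By the same filter $\iota$ does not fix $F$, so it exchanges two twigs.

By Filter~\ref{fil:inv}(1), the components of the third twig are alternately fixed and non-fixed, and the first and last are fixed. So its order $n$ satisfies $n\equiv3\pmod4$. Filter~\ref{fil:coprime} excludes $n=7$, and $n\geq13$ would give four points of type $2$. This leaves $(3,3,11)$ and $(5,5,3)$. For both, $\nu\geq16/33$ and the orders on $E$ are at most $22$, so $K_X^2>1/6000$. Also $\#\Gamma_S\in\{5,7\}$, so $\rho(X)\geq2$.

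\smallskip

\noindent\textbf{Case 4.} $m=17$. The bound \eqref{equ:nu} excludes $A=7$, and Filter~\ref{fil:types} excludes $A=4,5$.

If $A=2$, the centre has type $8$, and the types along a twig are $7,6,5,4,\dots$. So all orders are at most $7$. By \eqref{equ:primitive}, $s=1$ forces $j\geq4$. Hence $\vt_0\leq58/7$ and $K_X^2>1/4400$, a contradiction.

If $A=3$, the centre has type $5$. The types along a twig of order $\equiv1\pmod 3$ are $6,7,8,7,6,\dots$, and the twig of order $\equiv2$ would begin with type $4$. So the star is $(2,n_2,n_3)$ with $n_2\in\{4,7\}$ and $n_3\in\{7,10,13\}$. Here $s=1$ forces $3\mid j$, so $\vt_0\leq18-51/n_3$. For $n_2=7$ this gives $K_X^2>1/4100$, a contradiction.

For $n_2=4$, the only special valuation with $\vt\geq19/2$ is $(n_3,3,1)$, and it has $\vt'=21/4$. So $w<19/2$, whether or not it is the only member of $\Cc$. This gives $K_X^2>1/5400$. Also $\#\Gamma_S\leq5$, so $\rho(X)\geq2$.

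\smallskip

\noindent\textbf{Case 5.} $m=19$. Filter~\ref{fil:types} excludes $A=2,7$. For the other values of $A$ it gives the following.
\[
\begin{array}{c|c|l|l|l}
A&\text{centre}&\text{twig of order}\equiv1&\text{other twigs}&\text{stars}\\\hline
3&6&5,4,3,\dots&7,8,\dots&(2,4,7),\ (4,4,5),\ (4,5,7)\\
4&4&5,6,7,8,\dots&3,\dots&(3,5,5),\ (3,5,9),\ (3,5,13)\\
5&7&4,5,6,7,\dots&8,\dots\text{ and }6,5,4,\dots&(2,3,11),\ (2,3,16),\ (2,6,8),\\
&&&&(2,6,13),\ (2,8,11),\ (2,11,13)
\end{array}
\]
The stars with $\#\Gamma_S=4$ are $(4,5,7)$, $(3,5,13)$ and $(2,11,13)$. For these, Filter~\ref{fil:volume} gives $K_X^2>1/5100$, a contradiction. The others have $\#\Gamma_S\leq 3$, so $\rho(X)\geq2$. The last bound in Filter~\ref{fil:volume} gives $K_X^2>1/6000$, except for $(2,4,7)$, $(2,3,11)$ and $(2,3,16)$.

For $(2,4,7)$, the only special valuation with $s=1$ is $(2,1,1)$, by \eqref{equ:primitive}. It has $\vt=21/2$ and $\vt'=237/28$, and all others have $\vt\leq64/7$. So $\vt_0\leq21/2$ and $w\leq64/7$, which gives $K_X^2>1/5700$. For $(2,3,11)$ and $(2,3,16)$, the condition $s=1$ forces $j\geq10$. So $\vt_0<21/2$ and $K_X^2>1/5600$.
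\end{proof}

\subsection{Stars of $(-2)$-curves}

If $A=1$ and $E$ contains three singular points of $V$, of orders $n_1,n_2,n_3$, we say that $(V,E)$ has \emph{signature} $(m;n_1,n_2,n_3)$.

\begin{prop}\label{prop:A1}
Suppose that $A=1$.
\begin{enumerate}
\item If $K_X^2\leq1/6351$, then the signature is in Table~\ref{table:pairs}, or is $(7;2,3,9)$ or $(9;2,4,7)$.
\item If $\rho(X)=1$, then the signature is $(11;2,5,7)$ or $(13;3,4,5)$.
\end{enumerate}
In all these cases $m_F=m$, except that $m_F=7$ when $m=14$.
\end{prop}

\begin{proof}
\textbf{Case 1.} $m\leq10$. Since $\nu<1/4$, the star is $(2,2,2,3)$, or it has three twigs whose orders are not all equal.

If $m$ is even, then $\iota$ fixes $F$ by Filter~\ref{fil:inv}(2), so all orders are odd. Then $\nu\geq2/15$, so $m=10$, and $G$ fixes $F$. If $m$ is odd, the star $(2,2,2,3)$ would force $m=9$. Then $\sigma^3$ would fix $F$, contradicting Filter~\ref{fil:coprime}. So in all cases there are three twigs, $G$ fixes $F$, and the orders are prime to $m$.

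Now \eqref{equ:nu} and Filter~\ref{fil:volume} leave
\begin{gather*}
(5;2,3,7),\quad(7;2,3,8),\quad(7;2,3,9),\quad(7;2,3,10),\quad(7;2,4,5),\\
(9;2,4,5),\quad(9;2,4,7),\quad(9;2,4,8),\quad(9;2,5,5).
\end{gather*}
If $K_X^2\leq1/6351$, the same filter leaves $(7;2,3,8)$, $(7;2,3,9)$, $(9;2,4,5)$ and $(9;2,4,7)$.

We have $\#\Gamma_S=n_1+n_2+n_3-2$, so only $(7;2,4,5)$ satisfies the congruence in Filter~\ref{fil:rank}. This star carries three points of type $1$, while $S$ has at least four by Theorem~\ref{thm:AST}. So the action on $\widehat U$ is not free, and $\rho(X)\geq2$.

\smallskip

\noindent\textbf{Case 2.} $m=11$ or $13$. A twig of order $n$ carries the types $1,\dots,n-1$. By Filter~\ref{fil:types} there are three twigs, say of orders $n_1\leq n_2\leq n_3$. For $m=11$ the filter gives $n_1=2$, $n_2\leq5$ and $n_3\leq8$, with $n_3\leq7$ if $n_2\geq4$. For $m=13$ it gives $n_1\leq3$, $n_2\leq4$ and $n_3\leq5$. With $\lambda>0$, these are the signatures in Table~\ref{table:pairs}. Only $(11;2,5,7)$ and $(13;3,4,5)$ pass Filter~\ref{fil:rank}.

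\smallskip

\noindent\textbf{Case 3.} $m=14$. Suppose that $\iota$ fixes $F$. Then all orders are odd. Each twig carries a point of type $2$, and a twig of order at least $5$ carries two. So the star is $(3,3,3)$, contradicting $\nu>0$.

Hence Filter~\ref{fil:inv}(2) applies. Counting points of types $1$ and $3$, we see that there are exactly four twigs, all of order at most $5$, and at most one of order at least $4$. So the star is $(2,2,2,4)$, $(3,3,2,2)$ or $(3,3,2,4)$, where the first two twigs are exchanged. The signatures are $(14;2,4,8)$, $(14;3,4,4)$ and $(14;3,4,8)$. Filter~\ref{fil:volume} excludes the third and gives $K_X^2>1/5600$ for the second. The first two have $\#\Gamma_S=7$, so $\rho(X)\geq2$.
\end{proof}

\begin{table}[htbp]
\centering\small
\renewcommand{\arraystretch}{1.15}
\caption{The sixteen pairs $(V,E)$. The variable $x_i$ has weight $i$, the variable $t$ has weight $1$, and $\widetilde E=\{t=0\}$.}\label{table:pairs}
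\begin{tabular}{|c|l|}
\hline
\textbf{Signature}&\textbf{Equations of $\widetilde V$}\\\hline
$(7;2,3,8)$&$x_{15}^2+x_8^3x_6+x_6^5+x_8^2t^{14}$\\
$(9;2,4,5)$&$x_{15}^2+x_{10}^3+x_{10}x_4^5+x_4^3t^{18}$\\\hline
$(11;2,3,7)$&$x_{21}^2+x_{14}^3+x_6^7+x_{14}x_6t^{22}$\\
$(11;2,3,8)$&$x_{15}^2+x_8^3x_6+x_6^5+x_8t^{22}$\\
$(11;2,4,5)$&$x_{15}^2+x_{10}^3+x_{10}x_4^5+x_4^2t^{22}$\\
$(11;2,4,6)$&$x_{11}^2+x_6^3x_4+x_6x_4^4+t^{22}$\\
$(11;2,4,7)$&$x_7^2x_4+x_6^3+x_6x_4^3+x_7t^{11}$\\
$(11;2,5,5)$&$x_{10}^2+x_5^4+x_4^5+x_5x_4t^{11}$\\
$(11;2,5,6)$&$x_6^2x_4+x_6x_5^2+x_4^4+x_5t^{11}$\\
$(11;2,5,7)$&$x_7x_5+x_6^2+x_4^3,\quad x_7x_4+x_6x_5+t^{11}$\\\hline
$(13;2,4,5)$&$x_{15}^2+x_{10}^3+x_{10}x_4^5+x_4t^{26}$\\
$(13;3,3,4)$&$x_{12}^2+x_8^3+x_3^8+x_8x_3t^{13}$\\
$(13;3,3,5)$&$x_9^2+x_5^3x_3+x_3^6+x_5t^{13}$\\
$(13;3,4,4)$&$x_8^2+x_4^4+x_4x_3^4+x_3t^{13}$\\
$(13;3,4,5)$&$x_5^2x_3+x_5x_4^2+x_4x_3^3+t^{13}$\\\hline
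$(14;2,4,8)$&$x_7^2+x_4^3x_2+x_4x_2^5+t^{14}$\\\hline
\end{tabular}
\end{table}

\subsection{Existence and uniqueness of the pairs}

In Table~\ref{table:pairs}, let $G=\mu_m$ act by scaling $t$ if $m\neq14$. For $m=14$, let $G$ be generated by $\mu_7$ scaling $t$ and by $\iota(t,x_2,x_4,x_7)=(t,-x_2,-x_4,-x_7)$.

\begin{prop}\label{prop:pairs}
For each row of Table~\ref{table:pairs}, the quotient $(\widetilde V,\widetilde E)/G$ is a plt pair with the stated signature and $\alpha=1/m_F$. Every pair with this signature in Proposition~\ref{prop:A1} is isomorphic to it. Singular points of the same order on $E$ are exchanged by an automorphism of the pair.
\end{prop}

\begin{proof}
We view $\widetilde V$ as a deformation of a Fuchsian singularity, following the method of Pinkham and Looijenga \cite{Loo84}. For $t=0$, each row defines an isolated complete intersection surface singularity whose total degree exceeds the sum of the weights by $1$. Its ring is therefore the canonical ring of an orbifold curve. Reading off the stabilizers, this curve is $\PP^1(n_1,n_2,n_3)$. In the last row it is $\PP^1(2,2,2,4)$, with the four points in harmonic position. These presentations are classical; see \cite[\S4]{Ebe03}.

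The Jacobian criterion shows that the chart $t=1$ is smooth, apart from the origin in the rows
\[
(7;2,3,8),\ (9;2,4,5),\ (11;2,3,7),\ (11;2,4,5),\ (11;2,5,5),\ (13;3,3,4).
\]
There the singularities are $A_4,D_4,A_1,A_2,A_1,A_1$. Moreover $K_{\widetilde V}\sim0$, and only finitely many points of this chart have a non-trivial stabilizer. This proves the first assertion. For the last assertion, change the sign of the variable of highest weight.

For uniqueness, consider $R=\bigoplus_{i\geq0}H^0(i(K_{\widetilde V}+\widetilde E))$ and $t=\omega\in R_1$. We have $H^1(\widetilde V,i\widetilde E)=0$ for $i\geq0$, by Kawamata--Viehweg vanishing and $q=0$. So $R/(t)$ is the canonical ring of the orbifold $\widetilde E$. The subgroup $\mu_{m_F}$ acts trivially on $R/(t)$ and faithfully on $t$. Lift the generators and relations of $R/(t)$ to invariant ones. Then $R$ is defined by the equations for $t=0$ plus terms involving positive powers of $t^{m_F}$. For $m=14$, the existence of $\iota$ forces the harmonic position.

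Complete the square in the variable of highest weight whenever its square is a term of the equation. After this, exactly one monomial involving $t^{m_F}$ has the required degree, namely the one in the table. Its coefficient is non-zero, as otherwise $\widetilde U$ would have a non-Du Val point. Rescaling $t$ makes the coefficient $1$.

For $m=14$ it remains to identify $\iota$. Its action on $\widetilde E$ is determined by the four marked points. So two choices of $\iota$ differ by an automorphism of $(\widetilde V,\widetilde E)$ that preserves $\omega$ and fixes $\widetilde E$. This automorphism has finite order, because $K_{\widetilde V}+\widetilde E$ is ample and the pair is lc. It acts trivially on the tangent space at a general point of $\widetilde E$, so it is the identity.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
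Combine Theorem~\ref{thm:K3}, Proposition~\ref{prop:star} and Construction-Theorem~\ref{ct:blowup}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K_X^2\leq1/6351$. By Propositions~\ref{prop:A2} and~\ref{prop:A1}, we have $X\cong X_\Cc$ for a pair with one of eighteen signatures. Let $C_0\in\Cc$ attain $\vt_0$. By Construction-Theorem~\ref{ct:blowup}(2), every $C\in\Cc$ satisfies
\begin{equation}\label{equ:window}
\vt_0\geq\vt(C)>\max\Bigl\{\vt'(C_0),\ \frac{6351\,\alpha\lambda}{\vt_0}\Bigr\},
\end{equation}
and the intervals $[\vt',\vt)$ of the members of $\Cc$ have a common point. Two members over the same point have different values of $\vt$, since the slopes increase strictly.

\medskip

\noindent\textbf{Step 1.} We list the candidates for $C_0$, that is, the special valuations with $\vt^2>6351\alpha\lambda$.

They are read off from \eqref{equ:theta}. For $m\neq14$ the condition on $(n,j,s)$ is $\gcd(j,m+s)=1$. For $m=14$, the equation in Table~\ref{table:pairs} shows that the three points are $\frac12(1,1)$, $\frac14(3,1)$ and $\frac18(5,1)$. Here $k=7(n-j)+ns/2$, and the lattice condition says that $s$ is even for $n=2$, and that $s\equiv j\pmod2$ for $n=4,8$. The result is Table~\ref{table:candidates}.

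\begin{table}[htbp]
\centering\small
\renewcommand{\arraystretch}{1.35}
\caption{The candidates for $C_0$ and their intervals $[\vt',\vt)$.}\label{table:candidates}
\begin{tabular}{|c|c|l|}
\hline
\textbf{Signature}&$\alpha\lambda$&\textbf{Candidates}\\\hline
$(7;2,3,8)$&$1/168$&$(8)\,[\frac{41}6,\frac{57}8)$\\
$(7;2,3,9)$&$1/126$&$(9)^*\,[\frac{41}6,\frac{65}9)$\\
$(9;2,4,5)$&$1/180$&$(5)\,[\frac{31}4,\frac{41}5)$;\ \ $(4)\,[\frac{73}{10},\frac{31}4)$\\
$(9;2,4,7)$&$1/84$&$(7)^*\,[\frac{31}4,\frac{61}7)$\\\hline
$(11;2,3,7)$&$1/462$&$(7)\,[\frac{61}6,\frac{73}7)$;\ \ $(3)\,[\frac{113}{14},\frac{25}3)$;\ \ $(2)\,[\frac{131}{21},\frac{13}2)$;\ \ $(7,1,2)\,[\frac{67}{12},\frac{40}7)$;\\
&&$(7,2,2)\,[\frac{14}3,\frac{69}{14})$;\ \ $(3,1,2)\,[\frac{127}{28},\frac{14}3)$;\ \ $(7,1,3)\,[\frac{73}{18},\frac{29}7)$;\\
&&$(7,3,2)\,[\frac{15}4,\frac{29}7)$;\ \ $(7,5,1)^*\,[\frac{17}6,\frac{29}7)$;\ \ $(2,1,2)^*\,[\frac{76}{21},\frac{15}4)$\\
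$(11;2,3,8)$&$1/264$&$(8)\,[\frac{61}6,\frac{85}8)$;\ \ $(3)\,[\frac{63}8,\frac{25}3)$;\ \ $(2)\,[\frac{145}{24},\frac{13}2)$;\ \ $(8,1,2)\,[\frac{67}{12},\frac{93}{16})$;\\
&&$(8,2,2)^*\,[\frac{14}3,\frac{41}8)$;\ \ $(8,5,1)^*\,[\frac{17}6,\frac{41}8)$\\
$(11;2,4,5)$&$1/220$&$(5)\,[\frac{37}4,\frac{49}5)$;\ \ $(4)\,[\frac{87}{10},\frac{37}4)$;\ \ $(2)\,[\frac{119}{20},\frac{13}2)$;\ \ $(5,1,2)^*\,[\frac{41}8,\frac{27}5)$\\
$(11;2,4,6)$&$1/132$&$(6)\,[\frac{37}4,\frac{61}6)$;\ \ $(4)\,[\frac{25}3,\frac{37}4)$\\
$(11;2,4,7)$&$3/308$&$(7)\,[\frac{37}4,\frac{73}7)$;\ \ $(4)\,[\frac{113}{14},\frac{37}4)$\\
$(11;2,5,5)$&$1/110$&$(5)\,[\frac{87}{10},\frac{49}5)$ twice\\
$(11;2,5,6)$&$2/165$&$(6)\,[\frac{87}{10},\frac{61}6)$;\ \ $(5)\,[\frac{25}3,\frac{49}5)$\\
$(11;2,5,7)$&$1/70$&$(7)\,[\frac{87}{10},\frac{73}7)$;\ \ $(5)^*\,[\frac{113}{14},\frac{49}5)$\\\hline
$(13;2,4,5)$&$1/260$&$(5)\,[\frac{43}4,\frac{57}5)$;\ \ $(4)\,[\frac{101}{10},\frac{43}4)$;\ \ $(2)\,[\frac{137}{20},\frac{15}2)$;\ \ $(5,1,2)\,[\frac{47}8,\frac{31}5)$;\\
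&&$(5,3,1)\,[\frac{17}4,\frac{31}5)$;\ \ $(4,1,2)\,[\frac{111}{20},\frac{47}8)$\\
$(13;3,3,4)$&$1/156$&$(4)\,[\frac{29}3,\frac{43}4)$;\ \ $(3)\,[\frac{103}{12},\frac{29}3)$ twice\\
$(13;3,3,5)$&$2/195$&$(5)\,[\frac{29}3,\frac{57}5)$;\ \ $(3)\,[\frac{119}{15},\frac{29}3)$ twice\\
$(13;3,4,4)$&$1/78$&$(4)\,[\frac{103}{12},\frac{43}4)$ twice;\ \ $(3)^*\,[\frac{15}2,\frac{29}3)$\\
$(13;3,4,5)$&$1/60$&$(5)^*\,[\frac{103}{12},\frac{57}5)$;\ \ $(4)^*\,[\frac{119}{15},\frac{43}4)$\\\hline
$(14;2,4,8)$&$1/56$&$(8)\,[\frac{23}2,\frac{53}4)$;\ \ $(4)^*\,[\frac{39}4,\frac{23}2)$\\\hline
\end{tabular}
\end{table}

\medskip

\noindent\textbf{Step 2.} We treat the case $\Cc=\{C_0\}$.

Each candidate has $\vt'>1$, so it is admissible by itself, with volume $\alpha\lambda/(\vt\vt')$. This exceeds $1/6351$ exactly for the starred candidates. The others give the $39$ rows of Table~\ref{table:48} with one valuation.

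\medskip

\noindent\textbf{Step 3.} We treat the case $\#\Cc\geq2$.

By Table~\ref{table:candidates} and \eqref{equ:theta}, condition \eqref{equ:window} allows a second member only in the following four situations. In each we compute the volume by \eqref{equ:volume}.

\begin{enumerate}[label=(\alph*),leftmargin=2.2em]
\item The signature is $(11;2,5,n)$ and $\Cc=\{(n),(5)\}$. For $n=5,6,7$ this set is admissible, with $w=37/4$. The volumes are $2/19943$, $159/1216523$ and $20/132349$.

\item The signature is $(13;3,n_2,n_3)$, and all members have $j=s=1$.
\begin{itemize}
\item For $(3,3,4)$ and $(3,3,5)$, the set is $\{(3),(3)\}$. The volumes are $2/27521$ and $1/8294$.
\item For $(3,4,4)$, the sets $\{(4),(4)\}$ and $\{(4),(3)\}$ give $2/16211$ and $159/1183403$.
\item For $(3,4,5)$, the sets $\{(5),(4)\}$ and $\{(5),(3)\}$ give $11/71079$ and $20/120669$. The latter exceeds $1/6351$.
\end{itemize}
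These sets are admissible. In the last two signatures the set of all three valuations has $w=29/3$, so it is not admissible.

\item The signature is $(11;2,3,7)$ and $C_0=(7,5,1)$. The possible further members are $(2,1,2)$, $(3,1,3)$, $(7,1,4)$ and $(7,4,2)$. The slope from $C_0$ to $(7,4,2)$ is $\alpha/\vt'(C_0)\geq u$, which excludes it. The other three have the pairwise disjoint intervals $[\frac{76}{21},\frac{15}4)$, $[\frac{47}{14},\frac{31}9)$ and $[\frac{79}{24},\frac{47}{14})$, so exactly one of them occurs. The three resulting sets are admissible, with volumes $8/52635$, $180/1077901$ and $274/1587663$. Only the first is at most $1/6351$.

\item The signature is $(13;2,4,5)$ and $C_0=(5,3,1)$. The possible further members are $(4,1,2)$, $(5,2,2)$ and $(5,1,3)$. The slope from $C_0$ to either of the last two is $\alpha/\vt'(C_0)\geq u$, which excludes them. The set $\{(5,3,1),(4,1,2)\}$ is admissible, with volume $171/1496339$.
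\end{enumerate}

This gives the other nine rows of Table~\ref{table:48}. By Proposition~\ref{prop:pairs} and Construction-Theorem~\ref{ct:blowup}(1), each row defines exactly one klt stable surface up to isomorphism. The $48$ volumes are distinct, so the surfaces are pairwise non-isomorphic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank-one}]
Let $\rho(X)=1$ and $K_X^2\leq1/5100$. By Propositions~\ref{prop:A2} and~\ref{prop:A1} and Filter~\ref{fil:rank}, the signature is $(11;2,5,7)$ or $(13;3,4,5)$, and $\Cc$ has one member. This member satisfies $\vt^2>5100\alpha\lambda$.

For the first signature it is $(7)$ or $(5)$, with volume $1/6351$ or $1/5537$. For the second it is $(5)$, $(4)$ or $(3)$, with volume $1/5871$, $1/5117$ or $1/3973$. The last value is too large.

Conversely, for both pairs $\widetilde U$ is smooth, $G$ acts freely on it, and $e(\widetilde U)=23-\#\Gamma_S=m$. So $\rho(V)=e(U)=1$, and the four surfaces have rank one. Their uniqueness follows from Proposition~\ref{prop:pairs}.
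\end{proof}

\section{Remarks}

\begin{rem}
Since the volume determines the surface, Nos.~1, 37 and 48 of Table~\ref{table:48} are the three examples of \cite{AL19a} recalled in the introduction. The volume $1/8533$ of No.~29 is that of the last basket excluded in \cite[\S7]{LL26}. So this volume does occur, on a surface of higher rank.
\end{rem}

\begin{rem}
One would like to list all volumes below the first accumulation point $1/825$. We do not achieve this. Our proofs that $S$ is a K3 surface and that $\Gamma$ is a star both use the bound $K_X^2\leq1/5100$.
\end{rem}

\appendix

\section{The 48 surfaces}

Each row of Table~\ref{table:48} is the surface $X_\Cc$ built from the pair of Table~\ref{table:pairs} with the given signature. A repeated symbol, as in $(3),(3)$, means one valuation over each of the two points of that order.

{\footnotesize
\setlength{\tabcolsep}{3.5pt}
\renewcommand{\arraystretch}{1.1}
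\begin{longtable}{|r|c|c|c||r|c|c|c|}
\caption{The stable surfaces with $K_X^2\leq1/6351$, by increasing volume.}\label{table:48}\\
\hline
\textbf{No.}&$K_X^2$&\textbf{Signature}&$\Cc$&\textbf{No.}&$K_X^2$&\textbf{Signature}&$\Cc$\\\hline
\endfirsthead
\hline
\textbf{No.}&$K_X^2$&\textbf{Signature}&$\Cc$&\textbf{No.}&$K_X^2$&\textbf{Signature}&$\Cc$\\\hline
\endhead
\hline\endfoot
1&1/48983&(11;2,3,7)&(7)&25&2/18941&(13;2,4,5)&(5,1,2)\\
2&1/31863&(13;2,4,5)&(5)&26&5/46893&(11;2,5,5)&(5)\\
3&1/31075&(11;2,3,7)&(3)&27&171/1496339&(13;2,4,5)&(5,3,1), (4,1,2)\\
4&2/57035&(11;2,3,8)&(8)&28&8/68541&(11;2,3,8)&(8,1,2)\\
5&2/56459&(13;2,4,5)&(4)&29&1/8533&(14;2,4,8)&(8)\\
6&1/19943&(11;2,4,5)&(5)&30&2/17017&(11;2,4,5)&(2)\\
7&1/18733&(11;2,3,7)&(2)&31&8/67821&(13;2,4,5)&(4,1,2)\\
8&2/35409&(11;2,4,5)&(4)&32&1/8294&(13;3,3,5)&(3), (3)\\
9&1/17325&(11;2,3,8)&(3)&33&2/16359&(7;2,3,8)&(8)\\
10&1/16211&(13;3,3,4)&(4)&34&2/16211&(13;3,4,4)&(4), (4)\\
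11&1/14740&(11;2,3,7)&(7,1,2)&35&3/23287&(11;2,3,7)&(7,1,3)\\
12&2/27521&(13;3,3,4)&(3), (3)&36&6/45991&(11;2,4,7)&(4)\\
13&2/26715&(13;2,4,5)&(2)&37&159/1216523&(11;2,5,6)&(6), (5)\\
14&3/38831&(13;3,3,4)&(3)&38&6/44863&(13;3,3,5)&(3)\\
15&2/24827&(11;2,4,6)&(6)&39&159/1183403&(13;3,4,4)&(4), (3)\\
16&1/11439&(9;2,4,5)&(5)&40&8/58377&(11;2,5,6)&(6)\\
17&2/21489&(13;3,3,5)&(5)&41&8/57577&(13;3,4,4)&(4)\\
18&1/10626&(11;2,3,7)&(7,2,2)&42&2/14355&(11;2,3,7)&(7,3,2)\\
19&2/20735&(11;2,3,8)&(2)&43&1/6851&(13;2,4,5)&(5,3,1)\\
20&2/20367&(9;2,4,5)&(4)&44&2/13475&(11;2,5,6)&(5)\\
21&1/10175&(11;2,4,6)&(4)&45&20/132349&(11;2,5,7)&(7), (5)\\
22&2/19943&(11;2,5,5)&(5), (5)&46&8/52635&(11;2,3,7)&(7,5,1), (2,1,2)\\
23&3/29711&(11;2,4,7)&(7)&47&11/71079&(13;3,4,5)&(5), (4)\\
24&1/9779&(11;2,3,7)&(3,1,2)&48&1/6351&(11;2,5,7)&(7)\\
\end{longtable}
}

\end{document}
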